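\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theoremletter}{Theorem}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
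\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\LARGE\bf Cartan-rigid groups with an infinite\\[0.5ex] amenable normal subgroup}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
A countable group $\Gamma$ is Cartan-rigid if $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra, up to unitary conjugacy, for each of its free ergodic probability measure preserving actions. We prove that an infinite amenable normal subgroup is not an obstruction to Cartan-rigidity. Every finitely generated (locally finite)-by-(nonabelian free) group, for instance the non-rigid group $(\Z/2\Z)\wr\F_2$, is the quotient of a finitely generated Cartan-rigid group by an infinite locally finite normal subgroup. In crossed products by the groups that we construct, the Popa--Vaes dichotomy holds for the normalizers of all abelian subalgebras, although it fails for amenable subalgebras.
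\end{abstract}

\section{Introduction and main results}

The Cartan inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ of a free ergodic probability measure preserving (pmp) action contains exactly the same information as the orbit equivalence relation. The II$_1$ factor alone contains this information once its Cartan subalgebra is known to be unique. Following \cite{PV11}, a countable group $\Gamma$ is called \emph{$\cC$-rigid} if uniqueness up to unitary conjugacy holds for all its free ergodic pmp actions. Determining which groups are $\cC$-rigid is a basic problem in the classification of group measure space factors, see \cite{Io17} for a survey.

Building on the work of Ozawa and Popa \cite{OP07} on profinite actions, Popa and Vaes proved that nonabelian free groups and nonelementary hyperbolic groups are $\cC$-rigid \cite{PV11,PV12}. Ioana \cite{Io12} did the same for nondegenerate amalgams $\Gamma_1*_\Sigma\Gamma_2$ in which finitely many conjugates of $\Sigma$ have a finite intersection, and Vaes \cite{Va13} derived this from a general theorem on normalizers in amalgamated free products. Other classes were found in \cite{CIK13,BIP18}. Very recently, Chifan \cite{Ch26} obtained uniqueness of the group measure space Cartan subalgebra for actions of mapping class groups, and Zhao \cite{Zh26} proved uniqueness of the Cartan subalgebra for the Bernoulli actions of all nonamenable groups.

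The proofs of $\cC$-rigidity locate a Cartan subalgebra by using that it is regular and \emph{amenable}. They typically establish the following property, which is called $(\ast)$ in \cite[Section 5]{Va13}: every regular amenable subalgebra of a corner of a tracial crossed product $B\rtimes\Gamma$ intertwines into $B$. If $N\lhd\Gamma$ is infinite and amenable, then $L(N)\subset L(\Gamma)$ violates $(\ast)$. Accordingly, none of the above $\cC$-rigid groups has an infinite amenable normal subgroup.

In the other direction, a semidirect product $N\rtimes G$ with $N$ infinite and abelian is never $\cC$-rigid \cite[Section 5.5]{PV09}. As orbit equivalence does not distinguish amenable groups from abelian ones, it is natural to expect that every infinite amenable normal subgroup destroys $\cC$-rigidity. We show that this is false.

\begin{theoremletter}\label{thm.A}
Let $n\geq 2$ and let $\Gamma_0$ be a finitely generated group with a locally finite normal subgroup $N_0$ such that $\Gamma_0/N_0\cong\F_n$. There exist a finitely generated $\cC$-rigid group $\Gamma$ and a surjective homomorphism $\Gamma\to\Gamma_0$ whose kernel is infinite and locally finite.
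\end{theoremletter}

Thus $\Gamma=N\rtimes\F_n$ with $N$ infinite and locally finite. As far as we know, these are the first $\cC$-rigid groups with an infinite amenable radical. They do not have property $(\ast)$ and they are not C$^*$-simple, not even modulo a finite normal subgroup. For $n=2$, the group
$$\Gamma=(N\rtimes\Z)*_N(N\rtimes\Z)$$
is an amalgam of two amenable groups over an infinite normal subgroup. So the intersection hypothesis of \cite{Io12,Va13} is not necessary for $\cC$-rigidity, even when the amalgamated subgroup is amenable.

The wreath product $(\Z/2\Z)\wr\Gamma$ is not $\cC$-rigid and can serve as a new $\Gamma_0$. Iterating, we get a tower $\cdots\to\Gamma_2\to\Gamma_1\to\Gamma_0$ of surjections with locally finite kernels in which $\Gamma_1,\Gamma_3,\ldots$ are $\cC$-rigid and $\Gamma_2,\Gamma_4,\ldots$ are not.

Theorem \ref{thm.A} follows from our main result, which says that the dichotomy of \cite{PV11,PV12} holds for the \emph{abelian} subalgebras of arbitrary crossed products by $\Gamma$. Intertwining and relative amenability are recalled in Section \ref{sec.prelim}.

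\begin{theoremletter}\label{thm.B}
The group $\Gamma=N\rtimes\F_n$ in Theorem \ref{thm.A} can be chosen with the following property. Let $\Gamma\actson(B,\tau)$ be any trace preserving action and put $M=B\rtimes\Gamma$. If $p\in M$ is a nonzero projection and $A\subset pMp$ is an abelian von Neumann subalgebra, then
\begin{itemize}
\item $A\prec_M B$, or
\item $\cN_{pMp}(A)''$ is amenable relative to $B$ inside $M$.
\end{itemize}
\end{theoremletter}

In the two corollaries, $\Gamma=N\rtimes\F_n$ is the group constructed in the proof of Theorem \ref{thm.B}. The first one shows that $N$ cannot be made abelian by a measure equivalence.

\begin{corollaryletter}\label{cor.C}
In a countable group that is measure equivalent to $\Gamma$, every infinite abelian subgroup has an amenable normalizer. In particular, no group with an infinite abelian normal subgroup is measure equivalent to $\Gamma$.
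\end{corollaryletter}

\begin{corollaryletter}\label{cor.D}
The algebra $R=L(N)$ is the hyperfinite II$_1$ factor. For every trace preserving action $\F_n\actson(B,\tau)$, the crossed product $(B\ovt R)\rtimes\F_n$ by the diagonal action has no Cartan subalgebra.
\end{corollaryletter}

In Theorem \ref{thm.nonsingular}, we also obtain uniqueness of the Cartan subalgebra for all nonamenable, free, ergodic, nonsingular actions of $\Gamma$.

Commutativity enters the proof as follows. Weak compactness is deduced in \cite{OP07,PV11} from approximation properties of the group and amenability of the subalgebra. Amenability does not pass to ultraproducts, but commutativity does. We use this to show that, for abelian subalgebras, each finite part of the weak compactness property holds for all groups that are close enough to a given virtually free group (Theorem \ref{thm.open}). So weak compactness holds for a generic limit of virtually free groups. The states involved are built from square roots, as in \cite{OP07}. They converge because of Lieb's concavity theorem \cite{Li73}, in its geometric mean form \cite{PW75,An79}.

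We then find a space of such limits in which the generic group is (locally finite)-by-free and retains the notion of support that one has in a wreath product. Limits of virtually free groups with a locally finite normal subgroup appear in \cite{OOS07}, as examples of amenable lacunary hyperbolic groups. The use of Baire category in spaces of marked groups follows \cite{Ch00}. We exploit supports in the way Ozawa did for wreath products \cite{Oz04}, and we combine them with weak compactness along the lines of \cite{PV12,BIP18}.

Our groups are not explicit, and we do not know whether $\F_n$ can be replaced by an arbitrary nonamenable group in Theorem \ref{thm.A}. All $\ell^2$-Betti numbers of $\Gamma$ vanish, so we do not settle the conjecture that a nonzero $\ell^2$-Betti number in any degree implies $\cC$-rigidity.

\section{Preliminaries}\label{sec.prelim}

Let $(M,\tau)$ be a tracial von Neumann algebra. We write $\lambda(x)$ and $\rho(x)$ for left and right multiplication on $L^2(M)$, and we identify $x$ with $\lambda(x)$. For $u\in\cU(M)$, we put $W_u=\lambda(u)\rho(u^*)$. The basic construction of $B\subset M$ is $\langle M,e_B\rangle=\rho(B)'$. If $M=B\rtimes\Gamma$ and $F\subset\Gamma$, then $P_F=\sum_{g\in F}u_ge_Bu_g^*$ is the projection onto the closed span of the subspaces $Bu_g$, $g\in F$. In this way, $\ell^\infty(\Gamma)\subset\langle M,e_B\rangle$.

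Let $A\subset pMp$ be a von Neumann subalgebra. By Popa's criterion \cite[Theorem 2.1 and Corollary 2.3]{Po03}, we have $A\not\prec_MB$ if and only if some net $a_i\in\cU(A)$ satisfies $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in M$. Two Cartan subalgebras $A,B$ of a II$_1$ factor $M$ with $A\prec_MB$ are unitarily conjugate \cite[Theorem A.1]{Po01}.

One calls $P\subset pMp$ \emph{amenable relative to $B$} if $\tau|_{pMp}$ extends to a $P$-central positive functional on $p\langle M,e_B\rangle p$, see \cite[Definition 2.2]{OP07}. By the Cauchy--Schwarz inequality, it suffices to check centrality on a group of unitaries generating $P$. Relative amenability is transitive, and for amenable $B$ it is equivalent to amenability of $P$ \cite[Proposition 2.4]{OP07}. If $B\rtimes\Gamma$ is amenable relative to $B$, then restricting the functional to $\ell^\infty(\Gamma)$ shows that $\Gamma$ is amenable.

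A finitely generated virtually free group $\Lambda$ is residually finite and acts on a locally finite tree with finite vertex stabilizers. We fix such an action and a vertex $o$, and we put $\ell(g)=d(o,go)$. The function $\ell$ is proper. The following facts are classical.

\begin{lemma}[{\cite{BP93}, \cite[Section 12.3]{BO08}}]\label{lem.mult}
\leavevmode
\begin{enumerate}
\item The indicator function of $\{g\in\Lambda\mid\ell(g)=k\}$ is a Herz--Schur multiplier of norm at most $2(k+1)$. So the associated Fourier multiplier $p_k$ has norm at most $2(k+1)$ on every crossed product $B\rtimes\Lambda$.
\item There are finitely supported functions $\varphi_i:\F_n\to\C$ tending to $1$ pointwise such that the kernels $\varphi_i(gh^{-1})$ are completely contractive Schur multipliers.
\end{enumerate}
\end{lemma}

The next lemma is the superadditivity of the operator geometric mean. We include its short proof.

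\begin{lemma}[\cite{PW75,An79}]\label{lem.mean}
Let $\cH$ be an $M$-$M$-bimodule. For $x\in M_+$, define the positive operator $S(x)$ on $\cH$ by $S(x)\eta=x^{1/2}\eta x^{1/2}$. Then $S(x)+S(y)\leq S(x+y)$.
\end{lemma}
\begin{proof}
Denote by $\lambda,\rho$ the two actions on $\cH$. Put $Z=S(x)+S(y)$, $X=\lambda(x+y)+\eps$ and $Y=\rho(x+y)+\eps$, where $\eps>0$. The matrix $\bigl(\begin{smallmatrix}\lambda(x)&S(x)\\S(x)&\rho(x)\end{smallmatrix}\bigr)$ is positive, and likewise for $y$. So $\bigl(\begin{smallmatrix}X&Z\\Z&Y\end{smallmatrix}\bigr)\geq0$, which gives $ZX^{-1}Z\leq Y$. Since $X$ and $Y$ commute, we get $(X^{-1/2}ZX^{-1/2})^2\leq X^{-1}Y$. The square root is operator monotone, so $Z\leq X^{1/2}Y^{1/2}$. Now let $\eps\to0$.
\end{proof}

\section{Weak compactness near a virtually free group}

\subsection{States defined by partitions of unity}\label{sec.states}

Fix a finitely generated virtually free group $\Lambda$, a trace preserving action $\Lambda\actson\cB$ and a tracial von Neumann algebra $(\cM,\tau)$ containing $\cL=\cB\rtimes\Lambda$ in a trace preserving way. It is important that $\cM$ may be larger than $\cL$.

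For $s\in(0,1)$, attach independent random signs of mean $s$ to the edges of the tree. This defines a pmp action $\sigma$ of $\Lambda$ on a probability space $Z_s$. Let $\omega_g\in L^\infty(Z_s)$ be the product of the signs along $[o,go]$. Then $\omega_{gh}=\omega_g\sigma_g(\omega_h)$ and $\int\omega_g=s^{\ell(g)}$. We get a trace preserving embedding
$$\alpha_s:\cL\to(\cB\ovt L^\infty(Z_s))\rtimes\Lambda:\alpha_s(bu_g)=(b\ot\omega_g)u_g\;.$$
So $m_s=E_\cL\circ\alpha_s$ is normal, unital, trace preserving and completely positive, and $m_s(bu_g)=s^{\ell(g)}bu_g$.

Fix $r\in(0,1)$ and put $\Phi=m_r\circ E_\cL:\cM\to\cL$. We view the $P_F$, $F\subset\Lambda$, as projections on $L^2(\cM)$. For $u\in\cU(\cM)$, define $\delta(u)\geq0$ by
\begin{equation}\label{eq.delta}
\delta(u)^2=2-2\tau(u^*\Phi(u))=2-2\sum_{g\in\Lambda}r^{\ell(g)}\|P_{\{g\}}u\|_2^2\;.
\end{equation}

\begin{lemma}\label{lem.tight}
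For every $\eps>0$, there is a finite subset $F\subset\Lambda$ such that
$$\|(1-P_F)(\Phi(x)^{1/2})\|_2^2\leq\eps\,\tau(x)\quad\text{for all }x\in\cM_+\;.$$
\end{lemma}
\begin{proof}
We may assume that $x\in\cL_+$. Put $y=\Phi(x)=\sum_kr^kp_k(x)$. Since $\tau(p_k(x)z)=\tau(xp_k(z))$ for all $z\in\cL$, Lemma \ref{lem.mult} gives $\|p_k(x)\|_1\leq2(k+1)\tau(x)$. Every Fourier coefficient of $y$ has $L^1$-norm at most $\tau(x)$, and $\|\omega_g-1\|_1=1-s^{\ell(g)}$. So for every $k_0$,
$$\|\alpha_s(y)-y\|_1\leq\Bigl(\sum_{\ell(g)\leq k_0}(1-s^{\ell(g)})+4\sum_{k>k_0}(k+1)r^k\Bigr)\tau(x)\;.$$
Choose $k_0$, and then $s$, such that the expression in parentheses is at most $\eps$. These choices do not depend on $x$. By the Powers--St{\o}rmer inequality,
$$\sum_{g\in\Lambda}2(1-s^{\ell(g)})\,\|P_{\{g\}}(y^{1/2})\|_2^2=\|\alpha_s(y)^{1/2}-y^{1/2}\|_2^2\leq\eps\,\tau(x)\;.$$
So we can take $F=\{g\mid s^{\ell(g)}>1/2\}$.
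\end{proof}

Let $\cA\subset\cM$ be a unital abelian von Neumann subalgebra. A \emph{partition} is a finite set $Q$ of nonzero projections in $\cA$ with sum $1$. Because $\cA$ is abelian, the partitions are directed by refinement. We put
$$\xi_q=\Phi(q)^{1/2}\quad\text{and}\quad\Om_Q(T)=\sum_{q\in Q}\langle T\xi_q,\xi_q\rangle\quad\text{for }T\in\bB(L^2(\cM))\;.$$
Since $\sum_{q\in Q}\xi_q^2=1$, every $\Om_Q$ is a state.

\begin{proposition}\label{prop.states}
Let $T\in\bB(L^2(\cM))$ be a contraction that commutes with $\rho(\cB)$. Then the net $\Om_Q(T)$ converges. Moreover, for all $u\in\cN_\cM(\cA)$ and $a\in\cU(\cA)$,
\begin{align}
\limsup_Q|\Om_Q(W_u^*TW_u)-\Om_Q(T)|&\leq2\sqrt{2\delta(u)}\;,\label{eq.u}\\
\limsup_Q|\Om_Q(a^*Ta)-\Om_Q(T)|&\leq2\delta(a)\;.\label{eq.a}
\end{align}
\end{proposition}
\begin{proof}
{\bf Convergence.} On the $\cL$-$\cL$-bimodule $L^2(\cL)\ot_\cB L^2(\cL)$, consider the positive operators $S_Q=\sum_{q\in Q}S(\Phi(q))$. By Lemma \ref{lem.mean}, they decrease when $Q$ is refined. So they converge weakly. For $x,y\in\cL$, we have
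$$\Om_Q(xe_\cB y)=\sum_{q\in Q}\tau\bigl(E_\cB(\xi_qx)E_\cB(y\xi_q)\bigr)=\langle S_Q(x\ot_\cB y),1\ot_\cB1\rangle\;.$$
Hence $\Om_Q(xe_\cB y)$ converges. Since $T$ commutes with $\rho(\cB)$, we have $e_\cB u_g^*Tu_he_\cB\in\cB e_\cB$ for all $g,h\in\Lambda$. It follows that $\Om_Q(P_FTP_F)$ converges for every finite $F\subset\Lambda$. With $F$ as in Lemma \ref{lem.tight},
$$|\Om_Q(T)-\Om_Q(P_FTP_F)|\leq2\Bigl(\sum_{q\in Q}\|(1-P_F)\xi_q\|_2^2\Bigr)^{1/2}\leq2\sqrt\eps$$
for all $Q$. So $\Om_Q(T)$ converges.

{\bf Proof of \eqref{eq.u}.} Take an $\cM$-$\cM$-bimodule with a unit vector $\eta$ such that $\langle x\eta y,\eta\rangle=\tau(\Phi(x)y)$. Then $\|u^*\eta-\eta u^*\|=\delta(u)$. Given contractions $y_q\in\cM$, the operator $V:\vartheta\mapsto\sum_{q\in Q}q\vartheta y_q$ on this bimodule is a contraction, and
$$\sum_{q\in Q}\tau\bigl((\Phi(uqu^*)-u\Phi(q)u^*)y_q\bigr)=\langle V(u^*\eta),u^*\eta\rangle-\langle V(\eta u^*),\eta u^*\rangle\;.$$
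The right hand side has modulus at most $2\delta(u)$. We take the supremum over the $y_q$ and apply the Powers--St{\o}rmer inequality, obtaining
$$\sum_{q\in Q}\|\xi_{uqu^*}-u\xi_qu^*\|_2^2\leq\sum_{q\in Q}\|\Phi(uqu^*)-u\Phi(q)u^*\|_1\leq2\delta(u)\;.$$
Therefore $|\Om_Q(W_u^*TW_u)-\Om_{uQu^*}(T)|\leq2\sqrt{2\delta(u)}$. The map $Q\mapsto uQu^*$ is an automorphism of the directed set of partitions. So $\Om_{uQu^*}(T)$ and $\Om_Q(T)$ have the same limit, and \eqref{eq.u} follows.

{\bf Proof of \eqref{eq.a}.} Fix $\eps>0$. If $Q$ is fine enough, there are scalars $c_q$ of modulus one such that $a_Q=\sum_qc_qq$ satisfies $\|a-a_Q\|\leq\eps$. Then
$$\sum_{q\in Q}\|a\xi_q-c_q\xi_q\|_2^2=2-2\operatorname{Re}\tau(a^*\Phi(a_Q))\leq\delta(a)^2+2\eps\;.$$
The vectors $c_q\xi_q$ define the same state $\Om_Q$ as the vectors $\xi_q$. This proves \eqref{eq.a}.
\end{proof}

\subsection{Passing to nearby groups}

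Let $\Pi$ be a finitely generated group. Its normal subgroups form a compact metrizable subspace of $\{0,1\}^\Pi$. Let $\Gamma=\Pi/K$ be a quotient and let $E\subset\Pi$ be finite, with image $\bar E\subset\Gamma$. For $x$ in a tracial crossed product $B\rtimes\Gamma$, we write $d_E(x)=\|x-P_{\bar E}x\|_2$.

\begin{definition}
Let $k\geq1$ be an integer. We say that $\Gamma$ has \emph{property $\mathrm W(E,k)$} if the following holds for every tracial crossed product $M=B\rtimes\Gamma$ and every unital abelian von Neumann subalgebra $A\subset M$. Given $v_1,\ldots,v_k\in\cN_M(A)$, $a_1,\ldots,a_k\in\cU(A)$ and contractions $T_1,\ldots,T_k\in\langle M,e_B\rangle$, there is a state $\Om$ on $\bB(L^2(M))$ such that $\Om\circ\lambda=\tau=\Om\circ\rho$ and, for all $i,l$,
\begin{equation}\label{eq.W}
\begin{split}
|\Om(W_{v_i}^*T_lW_{v_i})-\Om(T_l)|&<4\,d_E(v_i)^{1/2}+5/k\;,\\
|\Om(a_i^*T_la_i)-\Om(T_l)|&<4\,d_E(a_i)^{1/2}+5/k\;.
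\end{split}
\end{equation}
\end{definition}

The constants in \eqref{eq.W} do not depend on the group. This is what allows us to treat unitaries whose Fourier coefficients decay arbitrarily slowly.

\begin{theorem}\label{thm.open}
Let $K\lhd\Pi$ be such that $\Lambda=\Pi/K$ is virtually free. For all $E$ and $k$, there is a neighborhood of $K$ such that $\Pi/K'$ has property $\mathrm W(E,k)$ for every $K'$ in this neighborhood.
\end{theorem}
\begin{proof}
Suppose that $K_j\to K$ and that none of the groups $\Gamma_j=\Pi/K_j$ has $\mathrm W(E,k)$. For each $j$, choose $M_j=B_j\rtimes\Gamma_j$, $A_j$, $v_{i,j}$, $a_{i,j}$ and $T_{l,j}$ for which no suitable state exists. Fix a free ultrafilter on $\mathbb N$, along which all limits in $j$ are taken. Let $\cM$, $\cB$ and $\cA$ be the tracial ultraproducts of the $M_j$, the $B_j$ and the $A_j$. Then $\cA$ is abelian, $v_i=(v_{i,j})_j$ normalizes $\cA$, and $a_i=(a_{i,j})_j\in\cU(\cA)$.

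The canonical unitaries of the $M_j$ define a homomorphism $g\mapsto u_g$ from $\Pi$ to $\cN_\cM(\cB)$. Since $K_j\to K$, we have $u_g=1$ for $g\in K$ and $E_\cB(u_g)=0$ for $g\notin K$. So $\cB\rtimes\Lambda\subset\cM$, as in Section \ref{sec.states}. For $x=(x_j)_j\in\cM$, put $d_E(x)=\|x-P_{\bar E}x\|_2$, where $\bar E$ now denotes the image of $E$ in $\Lambda$. Since $E_\cB$ is computed coordinatewise, $d_E(x)=\lim_jd_E(x_j)$. The formula
$$\langle T_lx,y\rangle=\lim_j\langle T_{l,j}x_j,y_j\rangle\quad\text{for }x,y\in\cM$$
defines a contraction $T_l$ on $L^2(\cM)$ that commutes with $\rho(\cB)$.

Choose $r\in(0,1)$ such that $r^{\ell(g)}\geq1-k^{-4}$ for all $g\in\bar E$. By \eqref{eq.delta}, every $u\in\cU(\cM)$ satisfies $\delta(u)^2\leq2(d_E(u)^2+k^{-4})$. Hence both $2\sqrt{2\delta(u)}$ and $2\delta(u)$ are at most $4d_E(u)^{1/2}+4/k$. By Proposition \ref{prop.states}, there is one partition $Q$ such that $\Om_Q$ satisfies all the strict inequalities \eqref{eq.W} for $v_i$, $a_i$ and $T_l$.

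Represent the elements $\Phi(q)$, $q\in Q$, by sequences $x_{q,j}\in(M_j)_+$ with $\sum_qx_{q,j}=1$. To do so, start from arbitrary positive representatives with sum $s_j$, multiply them on both sides by $\max(s_j,1)^{-1/2}$, and add $(1-s_j)_+$ to one of them. Define the states
$$\Om_j(T)=\sum_{q\in Q}\langle Tx_{q,j}^{1/2},x_{q,j}^{1/2}\rangle\quad\text{for }T\in\bB(L^2(M_j))\;.$$
Then $\Om_j\circ\lambda=\tau=\Om_j\circ\rho$. Since $\xi_q=(x_{q,j}^{1/2})_j$, each term in \eqref{eq.W} for $\Om_j$, $v_{i,j}$, $a_{i,j}$, $T_{l,j}$ converges to the corresponding term for $\Om_Q$. So \eqref{eq.W} holds for some $j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop.wc}
Assume that $\Gamma=\Pi/K$ has $\mathrm W(E,k)$ for all $E$ and $k$. Let $M=B\rtimes\Gamma$ be a tracial crossed product and $A\subset M$ a unital abelian von Neumann subalgebra. There is a state $\Om$ on $\bB(L^2(M))$ such that $\Om\circ\lambda=\tau=\Om\circ\rho$ and
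$$\Om(a^*Ta)=\Om(T)=\Om(W_v^*TW_v)$$
for all $T\in\langle M,e_B\rangle$, $a\in\cU(A)$ and $v\in\cN_M(A)$.
\end{proposition}
\begin{proof}
For every $x\in M$, we have $d_E(x)\to0$ as $E$ increases to $\Pi$. So any finite number of these equations can be satisfied up to an arbitrarily small error. The result follows from weak$^*$ compactness of the state space.
\end{proof}

\section{Construction of the groups}\label{sec.groups}

Let $\Gamma_0$ and $N_0$ be as in Theorem \ref{thm.A}. Write $G=\F_n$, with free generators $s_1,\ldots,s_n$. Since $G$ is free, $\Gamma_0=N_0\rtimes G$. Choose a finite subgroup $H_0<N_0$ that generates $\Gamma_0$ together with $G$. Put
$$H=H_0\times\Z/2\Z\quad\text{and}\quad\Pi=H*G=L\rtimes G\;,$$
where $L$ is the free product of the groups $H_g=gHg^{-1}$, $g\in G$. Let $K_0$ be the kernel of the natural surjection $\Pi\to\Gamma_0$ that kills $\Z/2\Z$. Then $K_0\subset L$ and $L/K_0\cong N_0$.

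For $X\subset G$, denote by $L_X$ the subgroup generated by the $H_g$, $g\in X$. Let $r_X:L\to L_X$ be the retraction that kills all other free factors. We have
\begin{equation}\label{eq.retr}
r_X\circ r_Y=r_{X\cap Y}\quad\text{and}\quad g\,r_X(w)\,g^{-1}=r_{gX}(gwg^{-1})\quad\text{for }g\in G\;.
\end{equation}
We call $K\lhd\Pi$ \emph{admissible} if $K\subset K_0$, $K\cap H=\{e\}$ and $r_X(K)\subset K$ for all $X\subset G$. Let $\cX_0$ be the set of admissible $K$ such that $\Pi/K$ is virtually free. It contains the trivial subgroup. Let $\cX$ be the closure of $\cX_0$. Admissibility is a closed condition, so every $K\in\cX$ is admissible.

\begin{lemma}\label{lem.dense}
For every finite $X\subset G$, the set of $K\in\cX$ such that $L_X$ has finite image in $\Pi/K$ is open and dense in $\cX$.
\end{lemma}
\begin{proof}
The set is open because finite index subgroups of $L_X$ are finitely generated. To prove density, fix $K\in\cX_0$ and a finite set $Z$ with $H\subset Z\subset\Pi$. We construct $K'\in\cX_0$ such that $K'\cap Z=K\cap Z$ and such that $L_X$ has finite image in $\Pi/K'$.

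As $\Pi/K$ is residually finite, there is a finite index normal subgroup $\Pi_1\lhd\Pi$ with $K\subset\Pi_1$ and $\Pi_1\cap Z=K\cap Z$. Put
$$J=\{w\in L\mid r_Y(w)\in K_0\cap\Pi_1\text{ for all }Y\subset G\}\;.$$
By \eqref{eq.retr}, $J$ is a normal subgroup of $\Pi$ that is invariant under all $r_Y$. Also, $K\subset J\subset K_0\cap\Pi_1$. Take a ball $D\subset G$ around $e$ such that $X\subset D$ and $Z\cap L\subset L_D$. Put $J_D=J\cap L_D$. Since $L/K_0$ is locally finite and $D$ has only finitely many subsets, $J_D$ has finite index in $L_D$.

Let $K'$ be the normal closure of $J_D$ in $\Pi$. From $K\cap Z\subset K'\subset K_0\cap\Pi_1$, we get $K'\cap Z=K\cap Z$, and in particular $K'\cap H=\{e\}$. Note that $K'$ is the normal closure in $L$ of the groups $gJ_Dg^{-1}=J\cap L_{gD}$, $g\in G$. Each of these is invariant under all $r_Y$. So $K'$ is admissible, and $L_X$ has finite image in $\Pi/K'$.

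It remains to see that $\Pi/K'$ is virtually free. The group $\Pi$ is the multiple HNN extension of $L_D$ with stable letters $s_i$ conjugating $L_{D\cap s_i^{-1}D}$ onto $L_{s_iD\cap D}$. Indeed, the pairs $\{g,s_ig\}\subset D$ form a tree with vertex set $D$, so the HNN relations just express $H_g$ as $gHg^{-1}$ for $g\in D$. Since $J$ is normal in $\Pi$, these conjugations induce isomorphisms between subgroups of $L_D/J_D$. Hence $\Pi/K'$ is a multiple HNN extension of the finite group $L_D/J_D$, and so it is virtually free.
\end{proof}

By Theorem \ref{thm.open}, for all $E$ and $k$, the set of $K\in\cX$ such that $\Pi/K$ has $\mathrm W(E,k)$ contains a dense open subset of $\cX$. By Lemma \ref{lem.dense} and the Baire category theorem, we can therefore choose $K\in\cX$ such that
\begin{itemize}
\item the group $\Gamma=\Pi/K$ has $\mathrm W(E,k)$ for all $E$ and $k$,
\item the group $N=L/K$ is locally finite.
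\end{itemize}
{\it We fix this group $\Gamma=N\rtimes G$ for the rest of the article.} We write $\gamma\mapsto\bar\gamma$ for the quotient map $\Gamma\to G$.

Since $K$ is admissible, the groups $H_g$ embed into $N$ and the $r_X$ induce endomorphisms of $N$. The kernel $K_0/K$ of $\Gamma\to\Gamma_0$ is locally finite. It contains an involution from every $H_g$, and the maps $r_{\{g\}}$ show that these involutions are distinct. So this kernel is infinite.

The image $N_X$ of $L_X$ is the set of fixed points of $r_X$ in $N$. By \eqref{eq.retr}, $N_X\cap N_Y=N_{X\cap Y}$. Thus for every $w\in N$, there is a smallest finite set $\supp w\subset G$ such that $w\in N_{\supp w}$. It is empty only for $w=e$, and $\supp(gwg^{-1})=g\supp w$ for $g\in G$. Multiplying $w$ on either side by an element of $H_g$ changes its support at most at the point $g$.

\begin{lemma}\label{lem.zeta}
There is a map $\zeta:\Gamma\to\operatorname{Prob}(G)$ such that
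$$\lim_{\gamma\to\infty}\|\zeta(\alpha\gamma\beta)-\bar\alpha\cdot\zeta(\gamma)\|_1=0\quad\text{for all }\alpha,\beta\in\Gamma\;.$$
\end{lemma}
\begin{proof}
Consider the Cayley tree of $G$ with edges $\{x,xs_i\}$, on which $G$ acts by left translation. For $\gamma=wg$ with $w\in N$ and $g\in G$, let $C(\gamma)$ be the vertex set of the smallest subtree containing $\supp w\cup\{e,g\}$. Let $\zeta(\gamma)$ be the uniform probability measure on $C(\gamma)$.

If $|C(\gamma)|\leq m$, then $g$ and $\supp w$ lie in the ball of radius $m$. Since $N$ is locally finite, it follows that $|C(\gamma)|\to\infty$ as $\gamma\to\infty$. For $h\in H$ and $s=s_i^{\pm1}$, we have
$$C(h\gamma)=C(\gamma)=C(\gamma h)\;,\quad|C(s\gamma)\mathbin{\triangle}sC(\gamma)|\leq2\;,\quad|C(\gamma s)\mathbin{\triangle}C(\gamma)|\leq2\;.$$
As these elements $h$ and $s$ generate $\Gamma$, the lemma follows.
\end{proof}

\begin{remark}
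Not every point of $\cX$ gives a $\cC$-rigid group. For $\Gamma_0=\F_n$ and $H=\Z/2\Z$, the normal closures of the commutator subgroups $[L_D,L_D]$ belong to $\cX_0$, and the corresponding quotients converge to $(\Z/2\Z)\wr\F_n$.
\end{remark}

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Let $\Gamma$ be the group of Section \ref{sec.groups}. Let $A\subset pMp$ be abelian with $A\not\prec_MB$. Put $P=\cN_{pMp}(A)''$ and $M_0=B\rtimes N$. Since $N$ is amenable, $M_0$ is amenable relative to $B$ inside $M$. So it suffices to prove that $P$ is amenable relative to $M_0$. Let $\Om$ be the state given by Proposition \ref{prop.wc} for the abelian algebra $A\oplus\C(1-p)$.

\smallskip
{\bf Step 1.} {\it We have $\Om(pP_Fp)=0$ for every finite $F\subset\Gamma$.}

Fix $m\geq1$. Since $A\not\prec_MB$, we can inductively choose $a_1,\ldots,a_m\in\cU(A)$ with
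$$\sum_{g,h\in F}\|E_B(u_g^*a_i^*a_ju_h)\|_2\leq1/m\quad\text{whenever }i\neq j\;.$$
Put $T_i=a_iP_Fa_i^*$. Then $\Om(T_i)=\Om(pP_Fp)$ and
$$T_iT_j=\sum_{g,h\in F}a_iu_g\,E_B(u_g^*a_i^*a_ju_h)\,e_Bu_h^*a_j^*\;.$$
For $x\in M$ and any bounded operator $T$, we have $|\Om(xT)|\leq\|x\|_2\|T\|$. So $|\Om(T_iT_j)|\leq1/m$ if $i\neq j$. With $T=\frac1m\sum_iT_i$, we get $\Om(pP_Fp)^2=\Om(T)^2\leq\Om(T^2)\leq2/m$. This proves Step 1.

\smallskip
Let $(\pi,\cH,\xi_0)$ be the GNS construction of $\Om$. Put $\xi=\pi(p)\xi_0$ and let $\cK$ be the closed span of $\pi(\lambda(M)\rho(M))\xi$. We write $x\eta y=\pi(\lambda(x)\rho(y))\eta$. Since $\Om\circ\lambda=\tau=\Om\circ\rho$, for $\eta=x\xi y$ and $z\in M$, both $\|z\eta\|$ and $\|\eta z\|$ are at most $\|x\|\,\|y\|\,\|z\|_2$. So both actions of $M$ on $\cK$ are normal. We denote the left action of $x\in M$ on $\cK$ simply by $x$.

Let $\kappa(T)\in\bB(\cK)$ be the compression of $\pi(T)$. The map $\kappa$ is unital, completely positive, and bimodular over $\lambda(M)$ and over $\rho(M)$. If $F$ is finite and $x,y\in M$ have finite Fourier support, then $P_F\lambda(x)\rho(y)=P_F\lambda(x)\rho(y)P_{F'}$ for some finite $F'$. By Step 1, $\pi(P_{F'})\xi=0$. So $\pi(P_F)$ vanishes on a dense subspace of $\cK$. We conclude that
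\begin{equation}\label{eq.c0}
\kappa(T)=0\quad\text{for all }T\in c_0(\Gamma)\;.
\end{equation}

For $f\in\ell^\infty(G)$, define $D_f\in\ell^\infty(\Gamma)\subset\langle M,e_B\rangle$ by $D_f(\gamma)=\int f\,d\zeta(\gamma)$, with $\zeta$ as in Lemma \ref{lem.zeta}. Put $\Theta(f)=\kappa(D_f)$. Then $\Theta$ is unital and completely positive. Let $\cS\subset\bB(\cK)$ be the $\sigma$-weakly closed span of all $x\Theta(f)y$ with $x,y\in M$ and $f\in\ell^\infty(G)$. We let $G$ act on $\ell^\infty(G)$ by left translation.

\smallskip
{\bf Step 2.} {\it The operators $\Theta(f)$ commute with the left action of $M_0$, and $u_g\Theta(f)u_g^*=\Theta(g\cdot f)$ for all $g\in G$. Moreover,}
\begin{equation}\label{eq.central}
\langle Sv\xi,v\xi\rangle=\langle S\xi,\xi\rangle\quad\text{\it for all }S\in\cS\text{ \it and }v\in\cN_{pMp}(A)\;.
\end{equation}

The operator $D_f$ commutes with $\lambda(B)$ and $\rho(B)$. By Lemma \ref{lem.zeta}, for every $\gamma\in\Gamma$, the operators $u_\gamma D_fu_\gamma^*-D_{\bar\gamma\cdot f}$ and $\rho(u_\gamma)D_f\rho(u_\gamma)^*-D_f$ belong to $c_0(\Gamma)$. By \eqref{eq.c0} and normality of the two actions, the first assertions follow and $\Theta(f)$ commutes with the right action of $M$.

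It suffices to prove \eqref{eq.central} for $S=\kappa(T)$ with $T=xD_fy$. This $S$ commutes with the right action. The unitary $w=v+1-p$ normalizes $A\oplus\C(1-p)$ and satisfies $pw=vp$. So
$$\langle S\xi,\xi\rangle=\Om(pTp)=\Om(W_w^*\,pTp\,W_w)=\langle S(v\xi w^*),v\xi w^*\rangle=\langle Sv\xi,v\xi\rangle\;.$$

\smallskip
{\bf Step 3.} {\it There is a unital completely positive $M$-bimodular map $\Psi:\langle M,e_{M_0}\rangle\to\cS$.}

Fix an end $\mathfrak e$ of the Cayley tree of $G$ and an integer $m\geq1$. For $g\in G$, define $f_g\in\ell^\infty(G)$ as follows: $f_g(x)=m^{-1/2}$ if $g$ is one of the first $m$ vertices of the ray from $e$ to $x\mathfrak e$, and $f_g(x)=0$ otherwise. Only finitely many $f_g$ are nonzero and $\sum_gf_g^2=1$. The rays from $e$ and from $s$ to the same end share at least $m-|s|$ of their first $m$ vertices. Therefore
\begin{equation}\label{eq.rays}
1-\frac{|s|}m\leq\sum_{h\in G}f_{sh}\,(s\cdot f_h)\leq1\quad\text{for all }s\in G\;.
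\end{equation}
For $T\in\langle M,e_{M_0}\rangle$ and $g,h\in G$, define $T_{g,h}\in M_0$ by $T_{g,h}e_{M_0}=e_{M_0}u_g^*Tu_he_{M_0}$. Put $c_{g,h}=\Theta\bigl((g^{-1}\cdot f_g)(h^{-1}\cdot f_h)\bigr)$. Then $(c_{g,h})$ is a finite positive matrix over the commutant of the left $M_0$-action. Writing $c_{g,h}=\sum_ld_{l,g}^*d_{l,h}$ with all $d_{l,g}$ in this commutant, we see that
$$(y_{g,h})\mapsto\sum_{g,h}u_g\,c_{g,h}\,y_{g,h}\,u_h^*$$
is a completely positive map from matrices over $M_0$ to $\cS$. It is unital by Step 2. With $\varphi_i$ as in Lemma \ref{lem.mult}, the maps
$$\Psi_{i,m}:\langle M,e_{M_0}\rangle\to\cS:\Psi_{i,m}(T)=\sum_{g,h}\varphi_i(gh^{-1})\,u_g\,c_{g,h}\,T_{g,h}\,u_h^*$$
are thus completely contractive.

For $x\in M$ and $s\in G$, put $x^{(s)}=E_{M_0}(xu_s^*)u_s$. Then $u_gx_{g,h}u_h^*=x^{(gh^{-1})}$, so that
$$\Psi_{i,m}(x)=\sum_{s\in G}\varphi_i(s)\,\Theta\Bigl(\sum_hf_{sh}\,(s\cdot f_h)\Bigr)\,x^{(s)}\;.$$
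By \eqref{eq.rays}, this converges in norm to $\sum_s\varphi_i(s)x^{(s)}$ as $m\to\infty$. The latter elements are uniformly bounded and converge to $x$ in $\|\cdot\|_2$, hence strongly on $\cK$. Let $\Psi_i$ be a pointwise $\sigma$-weak limit point of $(\Psi_{i,m})_m$ and let $\Psi$ be such a limit point of $(\Psi_i)_i$. Then $\Psi$ is completely contractive and $\Psi(x)=x$ for all $x\in M$. So $\Psi$ is unital and completely positive, and $M$ lies in its multiplicative domain. This proves Step 3.

\smallskip
The positive functional $T\mapsto\langle\Psi(T)\xi,\xi\rangle$ on $p\langle M,e_{M_0}\rangle p$ equals $\tau$ on $pMp$. By \eqref{eq.central}, it is invariant under conjugation by $\cN_{pMp}(A)$. So $P$ is amenable relative to $M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
We saw in Section \ref{sec.groups} that $\Gamma$ is finitely generated and surjects onto $\Gamma_0$ with an infinite locally finite kernel. Let $\Gamma\actson(X,\mu)$ be free, ergodic and pmp, and let $A$ be a Cartan subalgebra of $M=L^\infty(X)\rtimes\Gamma$. Since $\Gamma$ is nonamenable, $M$ is not amenable relative to $L^\infty(X)$. The dichotomy just proved gives $A\prec_ML^\infty(X)$. So $A$ is unitarily conjugate to $L^\infty(X)$.
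\end{proof}

\section{Proof of Corollaries \ref{cor.C} and \ref{cor.D}}

\begin{proof}[Proof of Corollary \ref{cor.C}]
Let $\Gamma'$ be measure equivalent to $\Gamma$. Then there are stably orbit equivalent free ergodic pmp actions $\Gamma\actson X$ and $\Gamma'\actson Y$, see \cite{Fu99}. So for some $k$, writing
$$D=\C^k\ot L^\infty(X)\;\subset\;B=M_k(\C)\ot L^\infty(X)\;\subset\;M=B\rtimes\Gamma\;,$$
we can identify $L^\infty(Y)\subset L^\infty(Y)\rtimes\Gamma'$ with $Dp\subset pMp$ for a projection $p\in D$. Let $\Sigma<\Gamma'$ be infinite and abelian, with canonical unitaries $(v_s)_{s\in\Sigma}$.

If $y\in M$ and $x$ is a partial isometry normalizing $D$, then
$$\|E_D(xv_sy)\|_2=\|xE_D(v_syx)x^*\|_2\leq\|E_D(v_s\,pyxp)\|_2\to0\quad\text{as }s\to\infty\;.$$
By density, $\|E_D(xv_sy)\|_2\to0$ for all $x,y\in M$. Since $E_B(z)=\sum_{i,j}e_{ij}E_D(e_{ji}z)$, we get $L(\Sigma)\not\prec_MB$. By Theorem \ref{thm.B} and the amenability of $B$, the normalizer of $L(\Sigma)$ generates an amenable von Neumann algebra. So the normalizer of $\Sigma$ in $\Gamma'$ is amenable. The last statement follows because $\Gamma'$ is nonamenable.
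\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.D}]
The center of $L(N)$ is abelian and regular in the nonamenable algebra $L(\Gamma)$. By Theorem \ref{thm.B} with $B=\C$, it has a minimal projection $z$. The distinct $G$-conjugates of $z$ are orthogonal and have the same trace, so $z$ is fixed by a finite index subgroup of $G$. Considering supports, we see that all orbits of this subgroup on $N-\{e\}$ are infinite. Hence $z=1$ and $L(N)$ is a factor. It is the hyperfinite II$_1$ factor because $N$ is infinite and locally finite.

We have $M:=(B\ovt R)\rtimes\F_n=B\rtimes\Gamma$, with $N$ acting trivially on $B$. If $A\subset M$ were a Cartan subalgebra, Theorem \ref{thm.B} would give $A\prec_MB$. By \cite[Lemma 3.5]{Va07}, this implies $B'\cap M\prec_MA'\cap M=A$. Since $R\subset B'\cap M$, a corner of $R$ would then embed into an abelian algebra, which is absurd.
\end{proof}

\section{Uniqueness of Cartan subalgebras for nonsingular actions}

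The passage from finite to arbitrary factors in \cite{HV12} and \cite[Section 8]{Va13} only involves abelian subalgebras. So it applies to our group $\Gamma$.

\begin{theorem}\label{thm.nonsingular}
Let $\Gamma\actson(X,\mu)$ be a free ergodic nonsingular action such that $M=L^\infty(X)\rtimes\Gamma$ is nonamenable. Then every Cartan subalgebra of $M$ is unitarily conjugate to $L^\infty(X)$.
\end{theorem}
\begin{proof}
Let $\Gamma\actson Y$ be the Maharam extension. Put $B=L^\infty(Y)$, so that $(\cM,\Tr)=B\rtimes\Gamma$ is the continuous core of $M$. Assume that the conclusion fails. We use the first part of the proof of \cite[Theorem A]{HV12}, which is valid for every group (see \cite[proof of Theorem 8.1]{Va13}). It provides a nonzero projection $p\in B$ of finite trace and a regular abelian subalgebra $A$ of $P=p\cM p$ such that $A\not\prec Bq$ for all projections $q\in B$ of finite trace.

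Define $\Delta:\cM\to\cM\ovt L(\Gamma)$ by $\Delta(bu_g)=bu_g\ot u_g$. We apply Theorem \ref{thm.B} to $\Delta(A)\subset P\ovt L(\Gamma)$, with $\Gamma$ acting trivially on $P$.

Suppose that $\Delta(A)\prec P\ot1$. Then there are a finite set $F\subset\Gamma$ and $\eps>0$ such that $T=\sum_{g\in F}pu_ge_Bu_g^*p$ satisfies
$$\Tr(TaTa^*)=\sum_{g,h\in F}\|E_B(u_g^*au_h)\|_{2,\Tr}^2\geq\eps\quad\text{for all }a\in\cU(A)\;.$$
The element of minimal $\|\cdot\|_{2,\Tr}$ in the closed convex hull of the $aTa^*$ is nonzero and positive, commutes with $A$ and has finite trace. One of its spectral projections defines a nonzero $A$-$B$-subbimodule of $L^2(p\cM)$ of finite $B$-dimension. Cutting by a suitable finite trace projection $q\in B$, we get the contradiction $A\prec Bq$.

So $\Delta(P)$ is amenable relative to $P\ot1$. The map $\Delta$ extends to a normal homomorphism $\langle\cM,e_B\rangle\to\cM\ovt\bB(\ell^2(\Gamma))$ sending $e_B$ to $1\ot e_\C$. Composing with this homomorphism, we get a $P$-central positive functional on the type I algebra $p\langle\cM,e_B\rangle p$ that extends the trace of $P$. Thus $P$ is amenable and the largest amenable direct summand of $\cM$ is nonzero. This summand is invariant under the dual action, which is ergodic on the center of $\cM$ because $M$ is a factor. So $\cM$ is amenable, and hence so is $M$. This contradicts our assumption.
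\end{proof}

\end{document}
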